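\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{CIT}{Classical involution theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sol}{\mathrm{Sol}}
\renewcommand{\phi}{\varphi}

\title{Simple $2$-fusion systems of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For each $r$, all but finitely many simple saturated fusion systems on $2$-groups of $2$-rank at most $r$ are shown to be either of Lie type in odd characteristic or Benson--Solomon systems. The Brauer--Fowler theorem for $2$-fusion systems follows.
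\end{abstract}
\maketitle

Brauer and Fowler \cite{BF} proved that only finitely many finite simple groups have an involution centralizer of a given order. For a simple fusion system on a $2$-group $S$, the smallest case of the corresponding statement comes from transfer. If a fully centralized involution has a centralizer of order $4$ in $S$, and $|S|>4$, then $S$ is dihedral or semidihedral, and Lynd's Thompson--Lyons transfer lemma \cite{Lynd} conjugates the involution into the center, a contradiction. That lemma was made for Aschbacher's program to classify simple $2$-fusion systems \cite{AComp}, in which the Benson--Solomon systems $\F_\Sol(q)$ of \cite{LO} are expected to be the only exotic ones. We confirm this expectation in every rank, up to finitely many exceptions.

\begin{thmA}
Let $r$ be a positive integer. With finitely many exceptions, a simple saturated fusion system on a $2$-group of $2$-rank at most $r$ is either the $2$-fusion system of a finite simple group of Lie type in odd characteristic, or a Benson--Solomon system.
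\end{thmA}

\begin{corB}
For each $n$, there are only finitely many simple saturated fusion systems on $2$-groups $S$ having a fully centralized involution $t$ with $|C_S(t)|\le n$.
\end{corB}

The alternating groups show that the rank must be bounded in Theorem~A, and $PGL_2(q)$ shows that simplicity is needed in Corollary~B. The prime matters too: there are several infinite families of exotic systems on $3$-groups of rank $2$ \cite{DRV}.

Complete lists were known for $2$-rank $2$ \cite{CG}, for sectional rank at most $4$ \cite{Oliver}, and for order at most $2^9$ \cite{AOV}; order $2^{10}$ is studied in \cite{Ten}. General results such as Walter's theorem for fusion systems \cite{AWalter} assume that the components of involution centralizers are known. No such assumption is made here. We use the following consequence of Theorems~1 and~2 of Aschbacher's monograph \cite{AQ}.

\begin{CIT}
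Let $\F$ be a simple saturated $2$-fusion system and $z$ a fully centralized involution. Suppose $C_\F(z)$ has a subnormal subsystem which contains $z$ and is isomorphic to the $2$-fusion system of $SL_2(q)$, with $q\equiv\pm1\pmod 8$. Then $\F$ is the $2$-fusion system of a finite simple group of Lie type in odd characteristic.
\end{CIT}

A large $2$-group of bounded rank contains a large homocyclic subgroup, which plays the role of a torus. We show that essential subgroups far from containing the torus produce reflections on it. These converge to a finite $2$-adic reflection group. A rational factor leads to $PSL_2(q)$ or to a classical involution, and the remaining possibility leads to $\F_\Sol(q)$.

Several ideas are borrowed. The appearance of $2$-adic reflection groups is modeled on the theory of $2$-compact groups \cite{DW}. Lemma~\ref{L:ab} is an argument of the kind used in the amalgam method. Section~2 is in the spirit of Hall's work on strongly closed dihedral subgroups \cite{Hall}, and the presentation in Section~4 imitates that of Tits for normalizers of tori \cite{Tits}.

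\section{Essential subgroups and notation}

Background on fusion systems is in \cite{AKO}. Maps are composed from left to right. For an abelian group $A$, the subgroup of $n$th powers is $A^n$. In this section and the next, $\F$ is a saturated fusion system on a finite $2$-group $S$.

Let $E$ be essential, so in particular fully normalized, and let $G$ be a model of $N_\F(E)$. Thus $E=O_2(G)$ contains $C_G(E)$, and $N_S(E)$ is Sylow in $G$. Fix $M\ge N_S(E)$ with $M/E$ strongly embedded in $G/E$. All involutions of $G/E$ are conjugate, and an involution inside $M/E$ and one outside it have product of odd order.

Let $a\in N_S(E)$ with $aE$ an involution. Call $y\in G-M$ \emph{$a$-admissible} if $y$ has odd order and $aE$ inverts $yE$. Then $y$ lies in the normal closure of $a$ in $E\gen{a,y}$.

\begin{lemma}\label{L:gen}
Choose one such element $a$ for each essential $E$. Then $\F$ is generated by $\Aut_\F(S)$ and the automorphisms induced by the $a$-admissible elements.
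\end{lemma}
\begin{proof}
Let $g\in G$. If $a^g\notin M$, then $a^gE=a^yE$ for an admissible $y$. If $a^g\in M$, the same applies to $gy_1$ for any admissible $y_1$. So $G$ is generated by admissible elements and the centralizer of $aE$. Elements of that centralizer act on the larger group $E\gen a$. Now use Alperin's fusion theorem and downward induction on $|E|$.
\end{proof}

\begin{lemma}\label{L:normal}
Let $\E$ be a saturated subsystem of $\F$ over $K\trianglelefteq S$, and let $\Gamma$ be the stabilizer of $\E$ in $\Aut_\F(K)$. Suppose $\F$ is generated by morphisms $\phi\colon P\to S$, each of which maps $P\cap K$ into $K$ by a composite of $\E$-morphisms and restrictions of members of $\Gamma$. Then $\E$ is weakly normal in $\F$, and it is normal if $\E=O^{2'}(\E)$.
\end{lemma}
\begin{proof}
The group $K$ is strongly closed. Every morphism between subgroups of $K$ is an $\E$-morphism followed by a member of $\Gamma$. In particular $\Gamma=\Aut_\F(K)$, so $\E$ is $\F$-invariant. The last assertion is Craven's theorem \cite{Craven}.
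\end{proof}

\begin{lemma}\label{L:ab}
Let $E$ be essential and let $A$ be a normal abelian subgroup of $S$ with $A\nleq E$. Set $B=A\cap E$, and let $\mathcal A$ be the nonempty set of $a\in N_A(E)-B$ with $a^2\in B$. For $a\in\mathcal A$ and $a$-admissible $y$, set
\[
V=BB^y,\qquad Z=B\cap B^y,\qquad \bar V=V/Z.
\]
\begin{enumerate}
\item[(a)] $V$ and $Z$ are normal in $E\gen{a,y}$, $Z\le Z(V)$, and $y$ centralizes $Z$ and $E/V$.
\item[(b)] $\bar V=\bar B\times\bar B^y$ is nontrivial and elementary abelian. On it, $y$ has no nontrivial fixed points, commutes with $E$, and is inverted by $a$.
\item[(c)] The map $x\mapsto[a,x]$ induces an isomorphism $\bar B^y\to\bar B$.
\item[(d)] One can choose $a$ and $y$ so that \textup{(c)} holds for every member of $\mathcal A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $[E,a]\le B$ and $[E,a^y]\le B^y$, and both $a$ and $a^y$ centralize $Z$. This gives (a). As $y$ acts nontrivially on $E$, it also gives $\bar V\ne1$.

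The group $O^2(E\gen{a,y})=[E,y]\gen y$ acts on the abelian group $\bar V$ as $\gen y$. So on $\bar V$, the element $y$ commutes with $E$ and is inverted by $a$. Write $\bar V=C_{\bar V}(y)\times Y$ with $Y=[\bar V,y]$. The subgroup $[Y,a]\le \bar B$ is both centralized and inverted by $a$, and $Y=[Y,a][Y,a^y]$. Hence $Y$ is elementary abelian and $C_Y(a)=[Y,a]\le\bar B$.

Since $\bar B\le C_{\bar V}(y)\times C_Y(a)$ and $C_{\bar B}(y)\le\bar B\cap\bar B^y=1$, we get $\bar B=C_Y(a)$. So $\bar V=Y$, and (b) and (c) follow.

For (d), choose $a$ and $y$ with $|Z|$ maximal, and let $a'\in\mathcal A$. The group $E\gen{a',a^y}$ contains an $a'$-admissible element $y'$, which normalizes $V$ and centralizes $Z$. By maximality $B\cap B^{y'}=Z$, so $BB^{y'}=V$. Thus $C_{\bar V}(a')=\bar B$.
\end{proof}

\section{Dihedral subsystems}

A dihedral $2$-group of order at least $8$ carries a unique saturated fusion system in which all involutions are conjugate. It is simple, and it is the system of some $PSL_2(q)$.

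\begin{proposition}\label{P:dih}
Let $L_1\times\dots\times L_k\le S$, with each $L_i$ cyclic of order $8$. Let $a_i\in L_i$ have order $4$, and set $v_i=a_i^2$. Assume that
\begin{enumerate}
\item every $\F$-conjugate of $\gen{a_i}$ is some $\gen{a_j}$;
\item some strongly closed subgroup $S_0$ contains every $L_i$ and acts on each by $\pm1$;
\item each $v_i$ is $\F$-conjugate to an element other than $v_1,\dots,v_k$.
\end{enumerate}
Then the $\F$-conjugates of the $v_i$ are precisely the involutions of $k$ dihedral groups $K_i\trianglelefteq S_0$, where $a_i\in K_i$. These groups generate their direct product $K$. The product $\E$ of the simple systems on the $K_i$ is a normal subsystem of $\F$.
\end{proposition}
\begin{proof}
Set $A=\gen{a_1,\dots,a_k}$ and $A_0=A^2$. Let $\V$ be the set of conjugates of the $v_i$. By (1) and the extension axiom, a fully centralized member of $\V$ is one of the $v_j$. So for $x\in\V$ there is a morphism $\phi_x\colon C_S(x)\to S$ sending $x$ to some $v_j$. If $x$ centralizes $A$, then $\phi_x$ permutes the $v_i$, and so $x$ is one of them. Applying $\phi_x$ now gives:
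\begin{equation}\label{E:prod}
\text{if $x\in\V$ centralizes $a_l$, then $xv_l\notin\V$.}
\end{equation}
In the same way, $A_0$ is its only fully normalized conjugate. Since $S_0$ is strongly closed and centralizes $A_0$,
\begin{equation}\label{E:cent}
\text{$N_{S_0}(A_0')$ centralizes $A_0'$ for every $\F$-conjugate $A_0'$ of $A_0$.}
\end{equation}

\emph{Step 1: the groups $K_i$.} Let $x\in\V$, let $I$ be the set of $i$ such that $x$ inverts $a_i$, and suppose $1,2\in I$. Write $\phi=\phi_x$ and $x^\phi=v_j$. For $i\in I$ we have $xv_i=x^{a_i}\in\V$, so $v_i^\phi$ inverts $a_j$ by \eqref{E:prod}. For $l\notin I$, the element $v_l^\phi$ centralizes $a_j$.

Pulling back conjugation by $a_j$ gives $\tau\in\Aut_\F(A_0\gen x)$ which fixes $x$ and each $v_l$ ($l\notin I$), and sends $v_i$ to $v_ix$ ($i\in I$). Then
\[
(A_0^{\tau})^{a_1}=\gen{x,\ v_1v_i\ (i\in I),\ v_l\ (l\notin I)}
\]
is normalized but not centralized by $a_1a_2$, contrary to \eqref{E:cent}. So $\V$ consists of the $v_i$ and the disjoint sets $\X_i$ of members inverting exactly $a_i$. Each $\X_i$ is nonempty, by (3) and an application of $\phi_x$ as in the next paragraph.

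Let $x\in\X_i$ with $x^{\phi_x}=v_j$. The map $\phi_x$ carries the $\gen{a_l}$ with $l\ne i$ onto the $\gen{a_l}$ with $l\ne j$, so it carries $v_i$ into $\X_j$. (Every $v_l$ is conjugate to a fully centralized $v_j$ by a morphism defined on $C_S(v_l)$; conversely, if $\X_j\neq\emptyset$, Sylow's theorem in $\Aut_\F(A)$ and the extension axiom put a member of $\V$ inverting $a_l$ in $S$, since the sign changes form a normal $2$-subgroup of $\Aut_\F(A)$.) Suppose $x'\in\X_i$ commutes with $x$. The images of $v_i$, $x'$ and $x'v_i$ lie in $\{v_j\}\cup\X_j$ and have product $1$, so one of them is $v_j$. Hence
\begin{equation}\label{E:comm}
\text{commuting members of $\X_i$ lie in the same coset of $\gen{v_i}$.}
\end{equation}

For $x\in\X_i$ we have $x\gen{a_i}=x^{L_i}\subseteq\X_i$. Let $K_i=\gen{x,w}$ be a maximal dihedral group containing $\gen{x,a_i}$ whose noncentral involutions lie in $\X_i$, where $\gen w$ has index $2$. If $\X_i\nsubseteq K_i$, then some $x'\in\X_i-K_i$ normalizes $K_i$, because $\X_i$ is a normal subset of the $2$-group $S_0$.

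This $x'$ raises $w$ to a power congruent to $-1$ modulo $4$. If $x^{x'}\in x\gen{w^2}$, then $x'$ centralizes an element of $x\gen w$, against \eqref{E:comm}. Otherwise $(xx')^2$ generates $\gen w$, and $\gen{x,x'}$ contradicts maximality. So $K_i=\gen{\X_i}\trianglelefteq S_0$. Since the $v_i$ are independent, the $K_i$ generate their direct product.

Let $Q=\gen{v_i,x}$ with $x\in\X_i$, and set $P=Q\times\prod_{l\ne i}K_l$. The map $\phi_x$ carries $Q$ into some $K_j$, with $x\mapsto v_j$, and carries the remaining factors to the remaining factors. Pull back conjugation by $a_j$ to $P$. Together with conjugation by $a_i$, it generates $\Aut(Q)$ and acts trivially on the other factors. Therefore $\E\subseteq\F$.

An $\F$-automorphism of a subgroup containing $K$ permutes the $K_i$ and so preserves $\E$. By Lemmas~\ref{L:gen} and~\ref{L:normal}, it remains to treat an essential subgroup $E$ with $K\nleq E$.

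\emph{Step 2: the case $A\nleq E$.} First, $A_0\le E$. Otherwise Lemma~\ref{L:ab}(c) fails for $A_0$, since $B^y\le S_0$ centralizes $A_0$. Now apply Lemma~\ref{L:ab} to $A$, with any $a$ and any admissible $y$. As $[a,B^y]\le A_0$, we have $B=A_0Z$.

Let $I=\{i\mid v_i\notin Z\}$. For $i\in I$, the element $v_i^y$ lies in some $\X_{\sigma(i)}$. Here $\sigma(i)\in I$ by Lemma~\ref{L:ab}(c), and $\sigma$ is injective by \eqref{E:comm}. So $V=ZQ$ with $Q=\prod_{i\in I}Q_i$, where $Q_i$ is a four-group in $K_i$.

The $Q_i$ are the only four-groups in $V$ whose involutions all lie in $\V$. Each is normalized by $a$, and hence by $y$. Thus $[E,y]=Q$.

The group $K^*=\prod_{l\notin I}K_l$ is normalized by $E$. Suppose $u\in N_{K^*}(E)-E$ with $u^2\in E$. Then $u$ centralizes $Q$, and $uE$ is conjugate to $a^yE$ in $E\gen{u,a^y}/E$. So $a^y$ acts on $Q$ as an element of $E$. But $E$ normalizes $A_0\cap Q$, and $a^y$ does not. Therefore $K^*\le E$.

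As $E$ commutes with $y$ on $Q$, we get $K\cap E=Q\times K^*$. Since $y$ preserves $\V$, it normalizes each factor $K_l$ of $K^*$. Having odd order, it centralizes that factor. So $y$ acts on $K\cap E$ as an $\E$-morphism.

\emph{Step 3: the case $A\le E$ is impossible.} Let $R_i$ be the cyclic subgroup of index $2$ in $K_i$, and set $R=\prod R_i$. Suppose $R\nleq E$, and apply Lemma~\ref{L:ab} to $R$. An element of $B^y$ lies in $S_0$, centralizes $A=A^y$, and acts on each $R_i$ with order at most $2$. So $[R,B^y]\le A_0\le B^2\le Z$, against part (c). Thus $R\le E_0:=C_{S_0\cap E}(A)$. Since $[E_0,K_i]\le R_i$, the group $K$ normalizes $E_0$.

Take $u\in N_K(E)-E$ with $u^2\in E$, and a $u$-admissible $y$. The normal closure of $u$ in the model acts on $A$ by sign changes and centralizes $E/(S_0\cap E)$. So $y$ centralizes $A$ and $E/E_0$, and acts nontrivially on $E_0$. Hence some $x\in\X_i$ acts outside $O_2(\Aut_\F(E_0))$.

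By the Baer--Suzuki theorem, $x$ inverts an element $g\ne1$ of odd order in $\Aut_\F(E_0)$. This $g$ centralizes $A$, and $[E_0,g]\le R_iR_i^g$. So $g$ acts nontrivially on the metacyclic group $R_iR_i^g$. Such a group is homocyclic of rank $2$ or is $Q_8$ (see \cite{CG}). In neither case can $g$ fix the element $a_i$ of order $4$.
\end{proof}

\section{Tori and roots}

We now consider a sequence of simple saturated systems $\F$ on $2$-groups $S$ of bounded $2$-rank, with $|S|\to\infty$. The index is suppressed, we pass to subsequences freely, and assertions are made for all late enough terms.

\begin{lemma}\label{L:torus}
There are constants $\rho\geq1$ and $c$, and subgroups $\hat T\trianglelefteq S$ isomorphic to $(\ZZ/2^N)^\rho$ with $N\to\infty$, such that $g^{2^c}\in\hat T$ for each $g\in S$ of order at most $2^{N+c}$.
\end{lemma}
\begin{proof}
The sectional rank of $S$ is bounded, since a maximal normal abelian subgroup is self-centralizing and of bounded rank. So $S$ has a powerful characteristic subgroup $P$ of bounded index \cite[Chapter~2]{DDMS}. Let $P_i$ be its subgroup of $2^i$th powers.

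The ranks of the groups $P_i/P_{i+1}$ are bounded and nonincreasing in $i$. On a subsequence, there are therefore constants $h,\rho\ge1$ and numbers $N\to\infty$ such that this rank is $\rho$ for $h\le i<h+2N$.

We use two facts from \cite[Theorems~1 and~4]{FA}. For $i\ge1$, the group $\Omega_j(P_i)$ has exponent at most $2^j$ and order $|P_i:P_{i+j}|$. Also, the $2^N$th powers of two elements of $P$ of order at most $2^{2N}$ commute. It follows that $\hat T=\Omega_N(P_h)=\Omega_N(P_{h+N})$ is homocyclic of rank $\rho$. Take $c$ with $2^c\geq2^h|S:P|$.
\end{proof}

Set $T=\hat T^{2^{c+2}}$, of exponent $2^m$, and $W=\Aut_\F(T)$. By the lemma, every morphism defined on $\hat T^4$ normalizes $T$.

\begin{definition}
A \emph{root} is a subgroup $Q\le S$, isomorphic to $C_2\times C_2$ or $Q_8$, with the following properties.
\begin{enumerate}
\item $|Q:Q\cap T|=2$, and $[T,Q]$ is cyclic of order at least $2^{m-1}$ and contains $Q\cap T$.
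\item If $Q$ is abelian, then $Q$ centralizes $\Omega_1(T)$, and $3$ divides $|\Aut_\F(Q)|$.
\item If $Q$ is quaternion, then $Q\,C_{\Omega_1(T)}(Q)$ has an $\F$-automorphism of order $3$ which normalizes $Q$ and is trivial on $C_{\Omega_1(T)}(Q)$.
\end{enumerate}
\end{definition}

Morphisms of $N_\F(T)$ carry roots to roots.

\begin{proposition}\label{P:roots}
Let $\D$ be a saturated subsystem of $\F$ over a subgroup containing $\hat T$. Then $\D$ is generated by $N_\D(T)$ and by automorphisms $y$ of order $3$ of subgroups $E$, with the following properties.
\begin{enumerate}
\item[(a)] $Q=[E,y]$ is a product of commuting roots $Q_1,\dots,Q_d$, each normalized by $y$.
\item[(b)] $y$ centralizes $C_T(Q)^2$, and no generator of $Q_i\cap T$ is a square in $E\cap T$.
\item[(c)] If $Z_0\le\Omega_1(T)$ is normal in $\D$, then $Q_i$ centralizes $Z_0$. If moreover $Q_i$ is abelian, it centralizes each $t\in T$ with $t^2\in Z_0$.
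\end{enumerate}
\end{proposition}
We call these $y$ \emph{root automorphisms}.

\begin{proof}
Set $A=\hat T$. By Lemma~\ref{L:gen}, we need only consider $\D$-essential subgroups $E$ with $A^4\nleq E$. Use the notation of Lemma~\ref{L:ab}. Choose $a_0\in\mathcal A\cap A^4B$, and first choose $y$ as in part (d). Set $\bar A=A/Z$ and $X=\bar B^y$. Then $X$ acts on $A$, and $\bar B=[a_0,X]\le\bar A^4$.

Take $1\ne x\in C_X(E)$. The endomorphism $\delta(t)=[t,x]$ of $A$ commutes with $E$, and $\delta^{-1}(Z)$ contains $B$. If it were larger, it would meet $\mathcal A$, against (d). So $\delta^{-1}(Z)=B$. In particular $tt^x\in B$, whence $\delta(A)\le A^2B=A^2Z$. Comparing the kernel and cokernel of $\delta$ on $\bar A$ gives $|\bar B|\ge|\bar A:\bar A^2|$. Therefore
\[
\bar B=\Omega_1(\bar A)\le\bar A^4.
\]

For $x\in X$, define $e_x\in\operatorname{End}(\bar B)$ by $e_x(t^2)=[t,x]$. This is well defined, because $x$ centralizes $\bar B$. The map $x\mapsto e_x$ is additive, and it is injective since $e_x(\bar a_0^2)=[\bar a_0,x]$.

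Each $e_x$ is idempotent. Indeed, write $b=s^4$ and $w=[s,x]$. Then $e_x(b)=w^2$, and $x$ inverts $w$, so $e_x(w^2)=w^2$.

An additive group of idempotents in characteristic $2$ is commutative, and $|X|=|\bar B|$. So there are bases $b_1,\dots,b_d$ of $\bar B$ and $x_1,\dots,x_d$ of $X$ such that $e_{x_i}$ is the projection onto $\gen{b_i}$. The group $E$ permutes the $b_i$.

The elements $\bar a^2$ with $a\in\mathcal A$ are exactly the nontrivial elements of $C_{\bar B}(E)$. By (d), each of them equals $b_1\cdots b_d$. Hence $E$ is transitive on the $b_i$, and $\mathcal A=a_0B$. It follows that (d), and everything just proved, holds for \emph{every} $a_0$-admissible $y$. Let $y$ be any such element.

The group $C_{\bar V}(E)$ has order $4$, so $y^3$ centralizes it. By Thompson's $A\times B$ lemma, $y^3$ centralizes $\bar V$, and hence $y^3=1$. Let $f\colon X\to\bar B$ and $f'\colon\bar B\to X$ be commutation with $a_0$ and with $a_0^y$. The relation $(a_0a_0^y)^3=1$ on $\bar V$ says that $f'=f^{-1}$. As $f(x_i)=b_i$, the element $y$ normalizes the preimage $V_i$ of $\gen{b_i,x_i}$.

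The group $Q_i=[V_i,y]$ is a four-group or $Q_8$, and $V_i=Q_iZ$. An element $t\in A$ with $\bar t^2=b_i$ normalizes $V$, centralizes $B$, sends $x_i$ to $x_ib_i$, and fixes $x_j$ for $j\ne i$. Since it preserves the commutator map $\bar V\times\bar V\to Z$, we get $[b_i,x_j]=1$. So the $Q_i$ commute, and their product is $[E,y]$.

Choose representatives $x_i\in Q_i$, and write $Q_i\cap A=\gen{v_i}$. As $a_0$ normalizes $V_i$ and $[E,y]\gen y$, it normalizes $Q_i$. So $[a_0,x_i]$ generates $\gen{v_i}$. Since $[B,x_i]\le\gen{v_i^2}$, we have $v_i\in[A^4,x_i]$.

The group $J=[A,x_i]$ is inverted by $x_i$, so $J\cap Z$ has exponent at most $2$. An element $w\in\bar J$ of order $4$ satisfies $w^2=e_{x_i}(w^2)=b_i$. Hence $\bar J^2$ is cyclic, and so is $J^4=[A^4,x_i]$. Moreover, $x_i$ inverts an element of order $4$ of the homocyclic group $A$, so $J$ has exponent at least $2^{N-1}$. This gives condition (1) for a root.

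If $Q_i$ is abelian, then it centralizes $B\ge\Omega_1(A)$, which gives (2). For (3), take $t\in J^4$ with $t^2=v_i$. The odd part of the automorphism of $V$ induced by $t$ followed by its $y$-conjugate acts with order $3$ on $Q_i$. It centralizes $Z\gen{v_j\mid j\ne i}$, which contains $C_{\Omega_1(A)}(Q_i)$.

Part (b) holds because $C_A(Q)\le B$, $B^2\le Z$ and $v_i\notin Z$. Part (c) holds because $Z_0\le B\cap B^y=Z$ and $B=\{t\in A\mid t^2\in Z\}$.
\end{proof}

Since $\F$ is simple, $T$ is not normal in $\F$, and so roots exist.

Identify $T$ with $\Lambda/2^m\Lambda$, where $\Lambda=\ZZ_2^\rho$. A root acts on $T$ as $\lambda\mapsto\lambda-f(\lambda)e$, with $e$ primitive and $f(e)\equiv2\pmod{2^{m-1}}$. Call the $W$-conjugates of these maps \emph{root reflections}, each labeled with its type, abelian or quaternion. By the extension axiom, a root reflection lying in $\Aut_S(T)$ is induced by a root of that type.

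Pass to a subsequence on which, for every $j$, the images modulo $2^j$ of $W$ and of the set of root reflections are eventually constant. The inverse limits are a group $W_\infty\le GL(\Lambda)$ and a compact $W_\infty$-invariant set $\Phi$ of labeled reflections. Write the reflection $\alpha\in\Phi$ as
\[
s_\alpha(\lambda)=\lambda-\alpha(\lambda)\alpha^\vee,\qquad\alpha(\alpha^\vee)=2.
\]
We normalize so that $\alpha^\vee$ is primitive in the quaternion type and twice a primitive vector in the abelian type. In both cases $\alpha(\Lambda)\subseteq\ZZ_2$.

The \emph{line} of $\alpha$ is $\QQ_2\alpha^\vee$. Call $\alpha$ and $\beta$ \emph{orthogonal} if $\alpha(\beta^\vee)=\beta(\alpha^\vee)=0$. The \emph{components} of $\Phi$ are the connected components for nonorthogonality.

\begin{proposition}\label{P:limit}
There are finitely many lines. If $\alpha$ and $\beta$ have distinct lines, then they are orthogonal or $\alpha(\beta^\vee)\beta(\alpha^\vee)\in\{1,2,3\}$. The span of the lines is the direct sum of the spans of the components. On its own span, each component generates either an irreducible Weyl group or the reflection group $G_{24}\cong C_2\times GL_3(2)$.
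\end{proposition}
\begin{proof}
Suppose the lines of $\alpha$ and $\beta$ are distinct and $s_\alpha s_\beta$ has infinite order. Let $w\equiv1\pmod4$ be a nontrivial power of it. If $w$ fixed both lines, the image of $w^2-1$ would lie in both. So we may assume that $\gamma=\alpha^w$ has a line different from that of $\alpha$.

Root reflections approximating $s_\alpha$ and $s_\gamma$ generate a $2$-group. After conjugation, they are induced by elements $x$ and $x'$ of roots. These have the same square, since the types agree and the lines agree modulo $2$. So both invert $g=x^{-1}x'$. The order of $g$ tends to infinity, as $s_\alpha s_\gamma=w^{\pm2}$. By Lemma~\ref{L:torus}, so does the order of $\gen g\cap T$. But $(\gen g\cap T)^2\le[T,x]\cap[T,x']$, which forces the two lines to coincide.

Thus $s_\alpha s_\beta$ has finite order, and its trace gives the second assertion. The product $\alpha(\beta^\vee)\beta(\alpha^\vee)$ is continuous and equals $4$ when $\alpha=\beta$. So compactness gives the first assertion.

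Two reflections with the same line agree on the span of the lines, since their product is unipotent and permutes a finite spanning set of lines. Consider the group generated by one component, acting on its span. An element fixing every line commutes with the reflections, so it is a scalar by connectedness. Its determinant is $\pm1$, so the scalar is $\pm1$. The group is therefore finite, and it is irreducible. The rest is the Clark--Ewing classification over $\QQ_2$ \cite{CE}.
\end{proof}

Fix $j\ge6$ so large that the lines are distinct modulo $2^{j-1}$. Each root acts modulo $2^j$ as a member of $\Phi$ of the same type. So it lies \emph{on} a well-defined line, and $W$ permutes the lines. Identify $\Omega_1(T)$ with $\Lambda/2\Lambda$, so that each $\alpha$ is a linear form on $\Omega_1(T)$. For quaternion $\alpha$, let $z_\alpha\in\Omega_1(T)$ be the image of $\alpha^\vee$.

\begin{proposition}\label{P:orth}
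Let $\D$ be as in Proposition~\ref{P:roots}, and let $Z_0\le\Omega_1(T)$ be normal in $\D$. Let $\alpha_1,\dots,\alpha_k\in\Phi$ be pairwise orthogonal, with lines permuted by $\Aut_\D(T)$. Assume that
\begin{enumerate}
\item either all $\alpha_i$ are abelian and $Z_0=1$, or all are quaternion, vanish on $Z_0$, and have $z_{\alpha_i}\in Z_0$;
\item each $\beta\in\Phi$ vanishing on $Z_0$ is orthogonal to all the $\alpha_i$, or has the line and type of one of them;
\item each orbit on these lines carries a root $Q$ of that type with $3$ dividing $|\Aut_\D(Q)|$.
\end{enumerate}
Then Proposition~\ref{P:dih} applies to $\D/Z_0$, giving dihedral groups $\bar K_1,\dots,\bar K_k$.

In the quaternion case, let $v_i\in T$ have order $4$ on the $i$th line. The $\D$-conjugates of $v_1,\dots,v_k$ lying over $\bar K_i$ generate a generalized quaternion group $K_i$, with $K_i/\gen{z_{\alpha_i}}\cong\bar K_i$ and $|K_i|\ge2^m$.
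\end{proposition}
\begin{proof}
Let $L_i\le T$ be the subgroup on the $i$th line of order $8$ in the abelian case, and of order $16$ in the quaternion case. Write $L_i^2=\gen{a_i}$ and $v_i=a_i^2$. By orthogonality and (1), the images of the $L_i$ modulo $Z_0$ have order $8$ and are independent.

Let $y$ be a root automorphism of $E$ in $\D$. By Proposition~\ref{P:roots}(c), assumption (2) applies to each factor of $[E,y]$. If one factor is on the $i$th line, then $a_i\notin E$, and otherwise $y$ centralizes $a_i$; both follow from Proposition~\ref{P:roots}(b). Since $N_\D(T)$ permutes the $L_i$, the set of subgroups $\gen{a_i}$ is closed under $\D$-conjugation.

Let $S_0$ consist of the elements acting on each $L_i$ by $\pm1$. It contains each $[E,y]$ and is respected by $N_\D(T)$, so it is strongly closed. With (3), this verifies the hypotheses of Proposition~\ref{P:dih}.

Now take the quaternion case, and let $\tilde\V$ be the set of $\D$-conjugates of the $v_i$. Suppose $v_iz\in\tilde\V$ with $z\in Z_0$. Map $v_iz$ to a fully centralized conjugate by a morphism defined on its centralizer. That conjugate generates some $\gen{v_l}$, and the morphism permutes the $\gen{a_l}$. Hence $z\in\gen{v_i^2}$.

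It follows that two members of $\tilde\V$ in the same coset of $Z_0$ are equal or inverse. A member $x$ that inverts $L_i$ is conjugate to $xz_{\alpha_i}$, so $x^2=z_{\alpha_i}$. Two such members whose images generate $\bar K_i$ therefore generate the required quaternion group. It is normalized by $S_0$, and so contains $[T,x]$.
\end{proof}

\section{Proof of Theorem A}

We keep the sequence of Section~3. It suffices to show that its late terms are of one of the two kinds in the theorem.

\subsection*{A Weyl group component}
Suppose some component generates a Weyl group. Choose an invariant nondegenerate symmetric form on its span. Choose $\alpha$ in the component with $(\alpha^\vee,\alpha^\vee)$ of least $2$-adic valuation. For $\beta$ not orthogonal to $\alpha$,
\[
\beta(\alpha^\vee)/\alpha(\beta^\vee)=(\alpha^\vee,\alpha^\vee)/(\beta^\vee,\beta^\vee)
\]
has valuation at most $0$. By Proposition~\ref{P:limit},
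\begin{equation}\label{E:long}
\parbox{0.8\textwidth}{each $\beta\in\Phi$ with $\beta(\alpha^\vee)$ even is orthogonal to $\alpha$, or has the same line and type as $\alpha$.}
\end{equation}
The same holds for all $W_\infty$-conjugates of $\alpha$. We may assume that a root $Q$ induces $s_\alpha$ modulo $2^j$.

If $\alpha$ is abelian, then $\beta(\alpha^\vee)$ is always even. Apply Proposition~\ref{P:orth} with $\D=\F$, $Z_0=1$, and the $W$-orbit of the line of $\alpha$. It gives a normal subsystem which is a product of systems of groups $PSL_2(q)$. By simplicity, $\F$ is one such system.

If $\alpha$ is quaternion, let $z=z_\alpha$. As $C_S(z)$ contains $\hat TQ$, we may assume after conjugation that $z$ is fully centralized. Set $\D=C_\F(z)$ and $Z_0=\gen z$, and take the $\Aut_\D(T)$-orbit of the line of $\alpha$. By \eqref{E:long}, Proposition~\ref{P:orth} applies.

So $\D/\gen z$ has a subnormal subsystem on $\bar K_1$ of type $PSL_2(q)$. Its preimage is subnormal in $\D$ (see \cite[Chapter~8]{AFit}). That preimage is the system on the quaternion group $K_1$ in which all elements of order $4$ are conjugate, namely the system of $SL_2(q)$. The classical involution theorem now applies.

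\subsection*{Components of type $G_{24}$}
Assume from now on that every component generates $G_{24}$. We recall some facts about this group (see \cite{DW,Cox}).

It acts on its lattice modulo $2$ as $GL_3(2)$, and its $21$ reflections correspond to the $21$ transvections. So all roots are quaternion, and $\alpha$ has a \emph{center} $z_\alpha$ and an \emph{axis}, which is a four-group. The three reflections with a given axis are orthogonal and have distinct centers. Any two orthogonal reflections share their axis or their center. If $ss'$ has order $4$, then for a suitable ordering $s$ and $s^{s'}$ share their axis. A Sylow $2$-subgroup is generated by reflections and fixes exactly one axis. Finally, $G_{24}$ is presented on three reflections by
\begin{equation}\label{E:pres}
s_i^2=(s_1s_2)^3=(s_1s_3)^3=(s_2s_3)^4=(s_1s_2s_3s_2)^4=1.
\end{equation}

Choose one axis in each component so that their product $U$ is normal in $S$. Let $\Sigma$ be the set of lines having these axes. By Sylow's theorem in the subgroup of $N_W(U)$ fixing each member of $\Sigma$, every line in $\Sigma$ carries a root.

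Proposition~\ref{P:orth} applies to $\D=N_\F(U)$ with $Z_0=U$. It gives quaternion groups $K_\alpha$ for $\alpha\in\Sigma$. They normalize one another and have distinct centers, so they commute. By condition (3) in the definition of a root, every root on $\alpha\in\Sigma$ lies in $K_\alpha$.

Call an automorphism $y$ of $P\le S$ \emph{standard} if it has order $3$ and $[P,y]=\prod_{\alpha\in I}Q_\alpha$ for some $I\subseteq\Sigma$, where each $Q_\alpha\le K_\alpha$ is a quaternion group of order $8$ normalized by $y$.

\begin{lemma}\label{L:std}
Standard automorphisms belong to $\F$. In particular, the roots on $\alpha\in\Sigma$ are exactly the subgroups of $K_\alpha$ isomorphic to $Q_8$.
\end{lemma}
\begin{proof}
Set $Q=[P,y]$ and $x_\alpha=v_\alpha^y$, and use bars modulo $U$. Since $P=QC_P(y)$, the group $\bar P$ centralizes $\bar x=\prod_{\alpha\in I}\bar x_\alpha$. This element is conjugate to $\prod_{\alpha\in I}\bar v_\alpha$. So a morphism $\phi$ of $\D$ defined on $PU$ carries it to a fully centralized conjugate of the form $\prod_{\beta\in I'}\bar v_\beta$, with $|I'|=|I|$.

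By Proposition~\ref{P:dih}, $\phi$ maps each $\bar x_\alpha$ to some $\bar v_\beta$, and maps $Q_\alpha$ into that $K_\beta$. Then $P^\phi$ permutes the $\gen{a_\beta}$ with $\beta\in I'$, so $[P^\phi,\prod_{\beta\in I'}a_\beta]\le Q^\phi$.

Pulling back gives an $\F$-automorphism of $P$ which is trivial on $P/Q$ and induces on each $\bar Q_\alpha$ the transvection fixing $\bar x_\alpha$. Conjugation by $\prod_{\alpha\in I}a_\alpha$ likewise induces the transvections fixing the $\bar v_\alpha$. From these two and inner automorphisms, we obtain $y'\in\Aut_\F(P)$ of odd order which agrees with $y$ on $Q$ and on $P/Q$.

The automorphisms trivial on both $Q$ and $P/Q$ form a $2$-group. They come from maps $P/Q\to Z(Q)$, so they commute with $y$. Hence $y'=y$.
\end{proof}

Let $T_0\le\Omega_j(T)$ be the subgroup corresponding to the span of all the lines. Set $C=C_S(T_0)$, and let $G$ be a model of $N_\F(C)$. As $C\ge\hat T$, the group $G$ normalizes $T$, and it induces $\Aut_\F(T_0)$ on $T_0$. We refer to the $G$-conjugates of roots as roots of $G$.

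For $\alpha\in\Sigma$, the group $R_\alpha=K_\alpha\cap C$ is cyclic of index $2$ in $K_\alpha$, and $[C,K_\alpha]\le R_\alpha$. Set $\bar K=\prod\bar K_\alpha$. By the normality in Proposition~\ref{P:dih}, a morphism of $\D/U$ defined on a subgroup of $\bar K$ containing all the $\bar a_\alpha$ extends to $\bar K$. So $R_\alpha U$ is strongly closed in $C_\F(T_0)$. It is also normal in the subgroup $G_0$ of $N_G(U)$ fixing each line in $\Sigma$.

An element of odd order in $C_{G_0}(C/R_\alpha U)$ centralizes $C$, so is trivial. This centralizer is thus a normal $2$-subgroup of $G_0$ containing $K_\alpha$. By Lemma~\ref{L:std}, $K_\alpha\trianglelefteq G_0$. By Sylow's theorem in $G_0$, the group $K_\alpha$ contains every root of $G$ on $\alpha$.

Conjugating, we obtain for \emph{every} line $\beta$ a quaternion group $K_\beta\le G$, generated by the roots of $G$ on $\beta$. Call these the \emph{root groups}. They are permuted by $G$, and $[C,K_\beta]\le R_\beta:=K_\beta\cap C$. Two of them commute if their lines share an axis or lie in different components.

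\begin{lemma}\label{L:N}
Let $N_\Psi$ be generated by the root groups of a component $\Psi$, and let $|R_\beta|=2^h$ for $\beta\in\Psi$. Then $N_\Psi$ is an extension of $(\ZZ/2^h)^3$ by $G_{24}$. Together with its family of root groups, it is determined up to isomorphism by $h$.
\end{lemma}
\begin{proof}
Fix generators $s_1,s_2,s_3$ as in \eqref{E:pres}, once and for all. Let $K_i=\gen{e_i,x_i}$ be the corresponding root groups, with $R_i=\gen{e_i}$. The $R_i$ are normal in $C$ and have independent involutions, so they generate $R_\Psi=R_1\times R_2\times R_3$. Each $x_i$ normalizes $R_\Psi$. So $R_\Psi$ contains all $R_\beta$ for $\beta\in\Psi$, and $N_\Psi=R_\Psi\gen{x_1,x_2,x_3}$.

The elements $x_1^{x_2}$ and $x_2^{x_1}$ lie in the same root group, so $(x_1x_2)^3\in R_1R_2$. Since $x_1x_2$ has no nontrivial fixed points on $R_1R_2$, this cube is trivial. The same applies to $x_1x_3$. We thus have the relations
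\begin{equation}\label{E:rel}
x_i^2=e_i^{2^{h-1}},\qquad(x_1x_2)^3=(x_1x_3)^3=1,\qquad[x,x^{x'}]=1.
\end{equation}
Here $(x,x')$ is each of the pairs $(x_2,x_3)$ and $(x_1,x_3^{x_2})$, suitably ordered.

Additively, write $e_l^{x_i}=e_l-c_{il}e_i$, with $c_{il}\in\ZZ/2^h$. The relations of order $3$ give $c_{12}c_{21}=c_{13}c_{31}=1$. Rescale $e_2$ and $e_3$ to make these four entries $-1$. Put $b=-c_{23}$ and $b'=-c_{32}$.

For the two pairs in \eqref{E:rel}, the root group of $x$ commutes with its $x'$-conjugate. This gives $bb'=2$ and $(1+b)(1+b')=2$. So $b'=-1-b$ and $b^2+b+2=0$. By Hensel's lemma, $b$ is determined by its parity, which is fixed by the choice of the $s_i$.

Modulo $R_\Psi$, the relations \eqref{E:rel} are those of \eqref{E:pres}. The group defined by $R_\Psi$, this action, and \eqref{E:rel} therefore has order at most $|R_\Psi||G_{24}|$. It maps onto $N_\Psi$, and $N_\Psi/R_\Psi$ maps onto $G_{24}$. So it is $N_\Psi$.
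\end{proof}

Set $N_0=\prod_\Psi N_\Psi\trianglelefteq G$, $R=\prod_\Psi R_\Psi$ and $S_1=S\cap N_0$. These products are direct. The group $S_1$ is generated by $R$ and the root groups it contains, and $[C,S_1]\le R$. As a product of $G$-conjugates of the groups $R_\alpha U$, the abelian group $R$ is normal in $C_\F(T_0)$.

\begin{lemma}\label{L:gen2}
$\F$ is generated by $\F_S(G)$, by root automorphisms, and by automorphisms which centralize $S_1$.
\end{lemma}
\begin{proof}
By Proposition~\ref{P:roots}, we need only consider an essential subgroup $E$ of $N_\F(T)$. If $C\le E$, its automorphisms in $N_\F(T)$ lie in $N_\F(C)=\F_S(G)$.

Otherwise, take $a\in N_C(E)-E$ with $a^2\in E$, and an $a$-admissible $y$. Then $y$ centralizes $T_0$, and hence $E/(E\cap C)$. Each automorphism of $E$ in $N_\F(T)$ acts on $E\cap C$ as a morphism of $C_\F(T_0)$ followed by an element of $G$. So it normalizes $E\cap R$. As $\Omega_1(R)\le T_0$, the element $y$ centralizes $E\cap R$.

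Hence $y$, and therefore $a$, acts nontrivially on $(E\cap C)/(E\cap R)$. Since $N_{S_1}(E)$ acts trivially on this section, and all involutions of the outer automizer are conjugate, we conclude that $S_1\le E$.

Now $y$ permutes the roots and fixes every line. So it normalizes, and hence centralizes, each root group in $S_1$. It also centralizes $R$. Apply Lemma~\ref{L:gen}.
\end{proof}

We now compare $\F$ with the Benson--Solomon systems, using these facts from \cite{LO,AC}. Let $(q^2-1)_2=2^{h+1}$. Then $\F_\Sol(q)$ is simple and exotic, and its Sylow group has $2$-rank $4$ and order $2^{3h+4}$. It has a self-centralizing subgroup $(\ZZ/2^h)^3$ with automizer $G_{24}$. Its involution centralizer is the system of $\mathrm{Spin}_7(q)$, which contains a central product of three copies of $SL_2(q)$ whose Sylow subgroups are conjugate in $\F_\Sol(q)$.

Everything proved so far applies to sequences of these systems. Being exotic, they have no Weyl group component. There is one component of type $G_{24}$, and the Sylow subgroups of the copies of $SL_2(q)$ lie in root groups. Comparing orders, for large $h$ we get $S=S_1$ and $G=N_\Psi$, with the parameter $h$ of Lemma~\ref{L:N}. By Lemma~\ref{L:gen2}, $\F_\Sol(q)$ is generated by $N_\Psi$ and root automorphisms. By Lemma~\ref{L:std}, it contains all standard automorphisms.

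Two orthogonal root groups with the same center come from orthogonal short roots of $\mathrm{Spin}_7(q)$. Their elements outside the torus anticommute: in the Clifford algebra they have the form $fe$ and $f'e$, with $f,f',e$ orthogonal vectors. By Lemma~\ref{L:N}, the same holds in each $N_\Psi$. So commuting roots in one component share their axis.

Consequently, the restriction of a root automorphism of $E$ to $P=E\cap S_1$ is $N_0$-conjugate to a standard automorphism. Indeed, $P$ fixes the axes of the roots involved, and it fixes some axis in each remaining component. By Sylow's theorem, an element of $N_0$ carries the product of these axes to $U$ and carries $P$ into $S_1$.

Return to $\F$. By Lemma~\ref{L:N}, we may transport a Benson--Solomon system to each $S\cap N_\Psi$. Let $\E$ be the product of these systems, a saturated system on $S_1$. It is generated by $\F_{S_1}(N_0)$ and standard automorphisms. It contains all standard automorphisms of subgroups of $S_1$, as one sees by projecting to the factors.

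Hence $\E\subseteq\F$ by Lemma~\ref{L:std}, and $N_G(S_1)$ preserves $\E$. Since $G=N_0N_G(S_1)$, each generator in Lemma~\ref{L:gen2} satisfies the hypothesis of Lemma~\ref{L:normal}. So $\E$ is normal in $\F$. By simplicity, $\F=\E$ and there is just one factor. This completes the proof of Theorem~A. \qed

\section{Involution centralizers}

\begin{proof}[Proof of Corollary~B]
Let $A$ be a maximal normal abelian subgroup of $S$. The involution $t$ centralizes a subgroup of $\Omega_1(A)$ of at least half its rank. So the rank of $A$ is bounded in terms of $n$, and hence so is the $2$-rank of $S$. By Theorem~A, we need only bound $|S|$ for the two families named there.

In $\F_\Sol(q)$ and in $PSL_2(q)$ all involutions are conjugate, so $C_S(t)=S$. Let $X$ be any other simple group of Lie type over a field of odd order $q$. Then $C_S(t)$ is Sylow in $C_X(t)$, which has a section $PSL_2(q^d)$ for some $d\geq1$ \cite[Section~4.5]{GLS}. So $(q^2-1)_2\le2n$. The Lie rank of $X$ is bounded along with the $2$-rank, and the order formulas bound $|S|$.
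\end{proof}

\begin{remark}
The passage to a limit makes the proof ineffective: it gives no explicit bound on the orders of the exceptions in Theorem~A. Nor does it decide whether any exception is exotic. It does show that an infinite family of new exotic simple $2$-fusion systems would have to have unbounded $2$-rank.
\end{remark}

\end{document}
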